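\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,bm}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\Fin}{F_{\rm in}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\stm}[2]{\par\medskip\noindent #1. {\it #2}\par\medskip}

\begin{document}

\title{Covariant classical correlation dynamics of retarded charges:\\
Decoupling of world lines below the cutoff $N^{-1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tian derived a covariant closed kinetic equation from action-at-a-distance
dynamics by assuming that each world line depends only on its own phase point.
We prove this decoupling, up to an explicit error at finite $N$, for charges with
retarded Li\'enard--Wiechert interaction in mean-field scaling. The equations of
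motion are deterministic and Poincar\'e covariant. The force is modified only
where $R<N^{-1/3}$ and $Rg<N^{-\gamma}$, with $R$ the retarded distance and $g$
the relative momentum, and $\gamma$ may be any number between $1/2$ and $2/3$.
For almost every weak incident wave in an explicit ensemble, all world lines stay
within $N^{-1/3+o(1)}$ of the characteristics of the unregularized
Vlasov--Maxwell system, with overwhelming probability. A typical particle never
meets the cutoff. The wave may also vanish as $N\to\infty$, and then any smooth
solution with compactly supported density is obtained. The best earlier
derivation uses rigid charges of radius larger than $N^{-1/12}$.
\end{abstract}

\maketitle

\section{Introduction and overview}

\subsection{Motivations}

When forces are retarded, the state of a many-body system is a bundle of
world-line segments, and the instantaneous positions and momenta obey no closed
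Liouville equation. Hakim \cite{Hakim} and Israel and Kandrup \cite{IK} built a
covariant statistical mechanics for this situation. Continuing their work, Tian
\cite{Tian} obtained a factorization theorem and a closed equation for the
one-body distribution, consisting of a Vlasov part and a collision term
(Proposition 3.4 there).

That result holds at $N=\infty$ and has two unproved inputs. One is a regularity
hypothesis on resolvents (Assumption 3.1 there). The other is the
Hakim--Israel--Kandrup (HIK) trial solution, in which each world line is a
function of a single phase point. Its justification for large finite $N$ is left
open in Sec.~II\,B of Ref.~\cite{Tian}. We address this problem for
electromagnetic interactions in mean-field scaling.

\subsection{Derivations of Vlasov equations: instantaneous and retarded forces}

For smooth instantaneous forces the mean-field limit is classical \cite{BH}. For
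the three-dimensional Coulomb force it was proved with cutoff radius
$N^{-\gamma}$ for $\gamma<1/3$ by Lazarovici and Pickl \cite{LP}, for
$\gamma<7/18$ by Gra{\ss} \cite{Grass}, and for $\gamma<5/12$ by Feistl-Held and
Pickl \cite{FP}. Duality methods, which start from the Liouville equation on
$N$-particle phase space, have removed the cutoff for the planar Coulomb force
\cite{DJ} and for sub-Coulomb forces in three dimensions \cite{NN}. A very recent
preprint announces its removal for instantaneous Coulomb repulsion in three
dimensions \cite{C3}.

Much less is known for retarded forces. Elskens, Kiessling and Ricci \cite{EKR}
and Golse \cite{Golse} treated particles of fixed size. The best derivation of
the Vlasov--Maxwell system known to us is Lazarovici's \cite{Laz}. It uses rigid
charges, which are not Lorentz covariant, of radius at least $N^{-\gamma}$ with
$\gamma<1/12$.

A direct comparison of trajectories meets an obstacle at $\gamma=1/2$. A particle
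has about $Na^2$ encounters with impact parameter of order $a$, and each
transfers a momentum of order $1/(Na)$. Suppose that the cutoff radius is $r$ and
that positions are known up to an error $\delta$. Then each of $N\delta^2$
encounters might have impact parameter $r$, and the total transfer $\delta^2/r$
is at most $\delta$ only if $r\ge\delta$. Statistical fluctuations force
$\delta\gtrsim N^{-1/2}$. But with $r$ above $N^{-1/2}$ a typical particle enters
the cutoff region many times.

\subsection{Overview of this paper}

We pass this obstacle for covariant retarded dynamics. The cutoff radius is
$N^{-\gamma}$ for a pair with relative momentum of order one, and at most
$N^{-1/3}$ for slow pairs. Theorem 4.1 shows that for $1/2<\gamma<2/3$ the HIK
decoupling holds for all $N$ particles at once, with error $N^{-1/3+o(1)}$. It
also shows that the probability for a given particle to meet the cutoff tends to
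zero. The plasma need not be small, the time need not be short, and there is no
hypothesis on resolvents.

The condition we do need is that the initial field be typical. We add to it a
weak continuous vacuum wave drawn from a fixed ensemble. This wave is part of the
Cauchy data and is shared by all particles. The evolution itself has no noise.

The proof uses retardation. Nothing in a half-space $k\cdot x\le u$, with $k$
null, can depend on a plane pulse that lies beyond it. A pulse of width $s$
shifts the impact parameter of an encounter by roughly $s^2$. In the same time
the unknown deviation from the Vlasov motion changes by only $O(\delta s)$, so it
cannot compensate the shift. A martingale indexed by null planes turns this into
a bound on the number of close encounters, one scale at a time.

Several ingredients are borrowed. The weight $\sqrt{\log N}$ on positions is from
Ref.~\cite{LP}, and the counting of encounters by distance and relative speed is
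from Refs.~\cite{Grass,FP}. Gaining regularity by integrating the field along
timelike curves goes back to Ref.~\cite{KS}. Null planes are Dirac's front form
\cite{Dirac}, and the motion of a charge in a plane wave is classical \cite{LL}.
Common noise is known to prevent collisions at fixed $N$ \cite{FGP,DFV}, and
generic deterministic perturbations are known to regularize differential
equations \cite{GG}.

Section II sets up the dynamics, Sec.~III estimates the close encounters, and
Sec.~IV proves the decoupling and factorization theorems. Section V discusses
what remains open. Two technical proofs are in the appendices.

Finally we fix the notation. The speed of light and the mass are $1$, and the
metric is ${\rm diag}(1,-1,-1,-1)$. Bold letters are $3$-vectors and $|\cdot|$ is
the Euclidean norm. A world line $x(t)=(t,\bx(t))$ has a Lipschitz momentum
$p(t)$, and $v=p/p^0$. The positive constants $C,c$ are independent of $N$, of
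the initial phase points, and of the amplitude and coefficients of the wave. The
number $N$ is always large. We also write:

\medskip
\begin{tabular}{ll}
$(a\wedge b)^{\mu\nu}$, $(Fv)^\mu$ \quad & $a^\mu b^\nu-a^\nu b^\mu$ and $F^{\mu\nu}v_\nu$;\\
$A\asymp B$ & $cB\le A\le CB$;\\
$A\ll B$ & $A\le N^{-c}B$;\\
w.o.p. & with overwhelming probability, i.e., at least $1-N^Ce^{-\log^2N}$.
\end{tabular}

\section{Retarded dynamics and the closed kinetic equation}

\subsection{Action-at-a-distance equations}

Let $x$ be an event and $y$ a world line with momentum $q$. At the retarded time
$t_*$ the vector $\ell=x-y(t_*)$ is future null. With $R=\ell\cdot q$, the
Li\'enard--Wiechert field is
\begin{equation}
F[y](x)=R^{-3}\,\ell\wedge\big[(1-\ell\cdot\dot q)\,q+R\,\dot q\big],
\label{LW}
\end{equation}
where $q$ and its proper-time derivative $\dot q$ are taken at $t_*$. As in
Ref.~\cite{Tian} there is no self-action. For $t>0$ the $N$ particles obey
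\begin{equation}
\frac{dp_i}{dt}=\Big[\Fin(x_i)+\frac1N\sum_{j\ne i}\chi_{ij}\,F[x_j](x_i)\Big]v_i,
\qquad
\chi_{ij}=\chi\big(R^2[N^{2/3}+N^{2\gamma}g^2]\big).
\label{Nbody}
\end{equation}
Here $\Fin$ is a vacuum Maxwell field and $g^2=(p_i\cdot p_j(t_*))^2-1$. The
smooth function $\chi$ has values in $[0,1]$, vanishes on $[0,1/2]$, and equals
$1$ on $[1,\infty)$. Since $R$ and $g$ are invariants, Eq.~(\ref{Nbody}) is
manifestly covariant when written in proper time. The region $Rg<N^{-\gamma}$ has
the form of the usual cutoff at the de Broglie length of the relative motion.

The points $z_i=(\bx_i(0),\bp_i(0))$ are independent with density $f_0$. All
world lines are straight for $t\le0$.

The limiting dynamics is a family of {\it reference lines} $y_z$, labeled by
their initial points $z\in{\rm supp}f_0$ and satisfying, in integrated form,
\begin{equation}
\frac{dq_z}{dt}=F(y_z)\,v_z,\qquad F=\Fin+\int F[y_{z'}]\,f_0(z')\,dz' .
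\label{ref}
\end{equation}
The density $f$ of $(\by_z(t),\bq_z(t))$ then solves the Vlasov--Maxwell system
\begin{equation}
p^\mu\partial_\mu f+F^{\mu\nu}p_\nu\frac{\partial f}{\partial p^\mu}=0,\qquad
\partial_\mu F^{\mu\nu}=4\pi\int p^\nu f\,\frac{d^3p}{p^0},\qquad dF=0
\label{VM}
\end{equation}
in the sense of distributions.

\stm{Assumption 2.1}{The probability density $f_0$ is smooth and compactly
supported, and $F_0$ is a smooth vacuum field. For $\Fin=F_0$, Eqs.~(\ref{ref})
and (\ref{VM}) have a classical solution on $[0,T]$ with $|\bq_z|\le P$.}

Every smooth initial field that satisfies the constraints arises from a suitable
$F_0$. We shall use the Glassey--Strauss theorem \cite{GS}: for smooth data
satisfying the constraints, with $f_0$ compactly supported, Eq.~(\ref{VM}) has a
unique local classical solution, which continues as long as the momenta in the
support of $f$ stay bounded. Thus $T$ is any time within the classical lifespan.
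According to the preprint \cite{OAI}, which we do not use, the lifespan is
infinite for fields with finite energy and bounded derivatives of all orders.

\subsection{Incident radiation}

Fix ten points $\bm\omega_\alpha$ on the unit sphere, no four of them coplanar.
Then any four of the null vectors $k_\alpha=(1,\bm\omega_\alpha)$ are linearly
independent. Fix $\varphi\in C_c^\infty(0,1)$ with integral $1$, an exponent
$\beta\in[0,1)$ and an amplitude $\sigma\in(0,1]$. For $s=1/2,1/4,\dots$ put
$\sigma_s=\sigma s^\beta/(\log_2s)^2$, and let
\begin{equation}
\Fin=F_0+\sum_{\alpha=1}^{10}k_\alpha\wedge A_\alpha'(k_\alpha\cdot x),\qquad
A_\alpha(u)=\sum_s\sum_{n\in\mathbb Z}\sigma_s\,s\,\theta_{\alpha,s,n}\,\varphi(u/s-n).
\label{wave}
\end{equation}
Each coefficient is a vector $\theta=(0,\bm\theta)$ with
$\bm\theta\perp\bm\omega_\alpha$ and $|\bm\theta|\le1$. The coefficients are
uniform in these discs and independent of each other and of the $z_i$. We call
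each term a {\it pulse}.

For all values of the coefficients, $\Fin-F_0$ is a continuous vacuum field
bounded by $C\sigma$. If $\beta>0$ it is H\"older continuous with exponent
$\beta$.

\subsection{Comparison of impulses}

All world lines below start in ${\rm supp}f_0$ and have momenta at most $P+3$.
Their speeds are therefore bounded away from $1$. For a receiver $x$ and a source
$y$ at equal-time distance $d$, this gives
$d\asymp|\bl|\asymp R\le C$, $d\le2|\bl|$, $|d\ell/dt|\le C$ and
$dt_*/dt\asymp1$.

The proper time of the retarded point advances at the rate $\ell\cdot v/R$.
Hence Eq.~(\ref{LW}) can be written along the receiver as
\begin{equation}
(F[y]v)^\mu\,dt=H_\nu\,dG^{\mu\nu}+K^\mu dt,\qquad
H=\frac{p}{\ell\cdot p},\qquad G=\frac{\ell\wedge q}{\ell\cdot q}.
\label{HG}
\end{equation}
All terms with $\dot q$ are contained in $H\,dG$. The remainder $K(\bl,p,q)$ is
smooth for $\bl\ne0$ and homogeneous of degree $-2$ in $\bl$. In particular,
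\begin{equation}
|F[y]v|\,dt\le Cd^{-2}\,dt+Cd^{-1}\,|dq(t_*)|.
\label{size}
\end{equation}
A plane wave has the form (\ref{HG}) too, with $H=p/(k\cdot p)$,
$G=k\wedge A(k\cdot x)$ and $K=0$.

Let $\psi$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$
on $[2,\infty)$. The {\it far impulse} over an interval $I=[t_0,t_1]$ is
\[
{\cal I}_b(x,y)=\int_I\psi(|\bl|/b)\,F[y](x)\,v\,dt .
\]

\stm{Lemma 2.2}{Consider two receivers $x,x'$, two families of sources
$y_z,y_z'$, and a measure $\mu$ of mass at most $1$ on the labels. Suppose that
the primed lines have accelerations bounded by $C$, and that
$\mu\{|\bl'|\le\varrho\}\le C\varrho^3$ for $\varrho\ge b$ and $t\in I$. Let $X$
and $W$ bound the differences in position and momentum between $x$ and $x'$ on
$I$, and between $y_z$ and $y_z'$ at the retarded times $t_*$ of the unprimed
pairs. There is a constant $C_*\ge1$ such that for $b\ge C_*X$
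\begin{equation}
\int|{\cal I}_b(x,y_z)-{\cal I}_b(x',y'_z)|\,d\mu\le
C\big[X+|I|X\log(2+1/b)+(|I|+V)(X+W)+B(t_0)+B(t_1)\big],
\label{comp}
\end{equation}
where
\[
V=\int_I|dp|,\qquad
B(t)=\int_{|\bl|\ge b}\frac{|\bq_z-\bq_z'|(t_*)}{|\bl|}\,d\mu .
\]
The same bound holds for the difference of the impulses of $\Fin$ on $x$ and
$x'$.}

{\it Proof.} The function $t'\mapsto t-t'-|\bx'(t)-\by_z'(t')|$ decreases at a
rate at least $c$. It vanishes at $t_*'$ and has modulus at most $2X$ at $t_*$.
Thus $|t_*-t_*'|+|\bl-\bl'|\le C_*X/2$ for a suitable $C_*$. The two retarded
momenta differ by at most $W_z+CX$, where $W_z=|\bq_z-\bq_z'|(t_*)$.

Include the factor $\psi$ in $H$ and $K$, and put $\lambda=b+|\bl'|$. Where
either of the two factors $\psi$ is nonzero we have
$|\bl|\asymp|\bl'|\asymp\lambda$, and
\begin{gather*}
|K-K'|\le C(X\lambda^{-3}+W\lambda^{-2}),\qquad
|H-H'|\le C(X\lambda^{-2}+W\lambda^{-1}),\qquad |H|\le C\lambda^{-1},\\
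|G-G'|\le C(X\lambda^{-1}+W_z),\qquad |dG'|\le C\lambda^{-1}dt,\qquad
|dH|\le C(\lambda^{-2}dt+\lambda^{-1}|dp|).
\end{gather*}
Insert these bounds in the identity
\[
H\,dG-H'dG'=(H-H')\,dG'+d[H(G-G')]-(G-G')\,dH
\]
and integrate, using $\int\lambda^{-3}d\mu\le C\log(2+1/b)$ and
$\int\lambda^{-2}d\mu\le C$. This gives Eq.~(\ref{comp}). For a plane wave the
same identity applies, with $|G-G'|\le CX$ because $A_\alpha$ is Lipschitz. The
smooth field $F_0$ contributes at most $C|I|(X+W)$. Q.E.D.

\medskip
We shall twice use the following consequence. Let $X(t)$ and $W(t)$ be the
largest differences up to time $t$ between two families of lines, and let
$E=\Lambda X+W$ with $\Lambda^2\ge\log(3+1/b)$. Suppose that Lemma 2.2 applies to
each receiver, with $|I|\le h$ and $V\le Ch$. Suppose also that the impulses not
covered by the lemma contribute at most $e+ChX(t_1)$ to the momentum differences.

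A source whose retarded time exceeds $t_0$ has $|\bl|\le h$. Hence
$B\le CW(t_0)+Ch^2W(t_1)$. Together with $X(t_1)\le X(t_0)+hW(t_1)$,
Eq.~(\ref{comp}) gives $E(t_1)\le CE(t_0)+Ch\Lambda E(t_1)+e$ for
$h\le1/\Lambda$. With $h=c/\Lambda$ and $c$ small we obtain
\begin{equation}
E(t_1)\le C_1\,[E(t_0)+e].
\label{step}
\end{equation}

\subsection{Existence and causality}

Call a solution of Eq.~(\ref{ref}) {\it regular} if $|\bq_z|\le P+1$,
$f\le\sup f_0$, and its accelerations are bounded. The lines of a regular
solution that meet a spacetime ball of radius $\varrho$ have $f_0$-measure at
most $C\varrho^3$. At every event the vector $\bl$ therefore has a bounded
density under $f_0$. By Eq.~(\ref{size}), the largest acceleration $a(t)$ up to
time $t$ satisfies $a(t)\le C+C\int_0^ta$, so $a\le C$. It follows that
\begin{equation}
\int_{|\bl|\le2b}|F[y_z]v|\,f_0\,dz\le Cb .
\label{nearV}
\end{equation}

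A {\it past set} is a closed set that contains the causal past of each of its
points. We need only the whole spacetime and the half-spaces
$k_\alpha\cdot x\le u$.

\stm{Proposition 2.3}{There is $\sigma_0>0$ such that, for $\sigma\le\sigma_0$
and all coefficients, Eq.~(\ref{ref}) has a unique regular solution on $[0,T]$.
Suppose that two fields (\ref{wave}) differ by at most $\eta>0$ on a past set.
Then, as long as one of two corresponding lines is in that set, their positions
and momenta differ by at most $C\eta\exp[C\sqrt{\log(3+1/\eta)}]$. In particular
they coincide there if the fields do.}

{\it Proof.} We first compare two regular solutions $y$ and $y'$. In the
definition of $X$ and $W$ use only the labels and times for which $y_z$ is in the
past set. The retarded points of these events are again in the set. On each step
take $b=C_*X(t_1)+\eta$ and $\Lambda^2=\log(3+1/\eta)$. Evaluate the difference
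of the incident fields along the unprimed line, and bound the near fields by
Eq.~(\ref{nearV}). Then Eq.~(\ref{step}) holds with $e=C\eta$. Iterating it
$C\Lambda$ times gives the stated bound, which tends to zero with $\eta$.

For existence, keep finitely many scales $s$ in Eq.~(\ref{wave}). The Cauchy data
are then smooth. The classical solution has the form (\ref{ref}) by uniqueness
for Maxwell's equations, and its flow preserves phase volume. It is thus regular
while its momenta are at most $P+1$. Comparison with the solution of Assumption
2.1 bounds them by $P+1/2$ if $\sigma_0$ is small. By the Glassey--Strauss
theorem the solution reaches time $T$.

The truncated waves converge uniformly, and hence so do the solutions. The limit
is regular. Lemma 2.2 and Eq.~(\ref{nearV}) allow us to pass to the limit in the
integrated equations. Q.E.D.

\medskip
To have an $N$-body dynamics defined for all data, multiply the spatial force in
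Eq.~(\ref{Nbody}) by a smooth function of $\bp_i$ with values in $[0,1]$, equal
to $1$ for $|\bp_i|\le P+2$ and to $0$ for $|\bp_i|\ge P+3$. From now on $x_i$
denotes the solution of this {\it truncated system}. We shall see that w.o.p.\
the truncation never acts.

\stm{Lemma 2.4}{The truncated system has a unique solution on $[0,T]$, which
depends continuously on the $z_i$ and the coefficients. If two incident fields
agree on a past set, the solutions agree in that set.}

The proof is in Appendix A.

\section{Analysis of close encounters}

From now on we assume
\begin{equation}
\frac12<\gamma<\frac{2+\beta}{3+3\beta},\qquad N^{-\epsilon}\le\sigma\le\sigma_0,
\qquad\text{where}\quad 3\epsilon=\frac13-\gamma\,\frac{1+\beta}{2+\beta}.
\label{range}
\end{equation}
These conditions imply $\gamma\le2/3-6\epsilon$ and $0<36\epsilon\le1-\beta$. We
use the scales
\[
r=N^{-\gamma},\quad b_0=N^{-1/3}\log^2N,\quad \delta=N^{-1/3+\epsilon},\quad
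w_0=N^{1/3}r,\quad w_1=N^{-1/12-\epsilon/8}.
\]
They satisfy $\delta^2\ll r$ and $\delta\ll w_0\le N^{-1/6}\ll w_1$. We write
$y_i=y_{z_i}$. Given the wave, the lines $y_i$ are independent.

\subsection{Passages of reference lines}

\stm{Lemma 3.1}{Let $J\subset[0,T]$ be an interval with $|J|\le1/\log N$, and let
$a\le3\delta$ and $w\ge w_0$. Suppose that
\begin{equation}
|\by_z-\by_{z'}|\le a\quad\text{and}\quad|\bq_z-\bq_{z'}|\le w
\quad\text{at some time in }J .
\label{pass}
\end{equation}
Then $\bq_z-\bq_{z'}$ and $\bv_z-\bv_{z'}$ vary on $J$ by at most $Cw/\log N$. If
$|J|\ge a/w$, then for each $z$ the labels $z'$ satisfying (\ref{pass}) have
$f_0$-measure at most $Ca^2w^4|J|$.}

{\it Proof.} Let $X$ and $W$ be the largest differences between the two lines on
$J$, so that $X\le a+W/\log N$. Apply Lemma 2.2 to these two receivers, with
identical sources and $b=C_*X+1/N$, and use Eq.~(\ref{nearV}). The momentum
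difference varies by at most $C(\delta+W/\log N)$. Hence $W\le2w$, and the claim
for the momenta follows. The claim for the velocities follows from it, because
each momentum varies by at most $C/\log N$.

Under (\ref{pass}) the lines stay within distance $3a$, with momentum difference
at most $2w$, on a subinterval of length $a/w$. Since $f$ is bounded, the mean
time spent in this state during $J$ is at most $Ca^3w^3|J|$. Markov's inequality
gives the second claim. Q.E.D.

\medskip
A sum of independent indicators exceeds twice its mean by $\log^2N$ with
probability at most $e^{-\log^2N}$. Fix $b\in[b_0,\delta]$ and take a union bound
over $i$, dyadic $w$ and a polynomial family of intervals. Then w.o.p.
\begin{equation}
\#\{j\ne i:\ |\by_i-\by_j|\le3b,\ |\bq_i-\bq_j|\le w\text{ at some time in }J\}
\le C(Nb^2w^4|J|+\log^2N)
\label{count}
\end{equation}
for all $i$, all $w\in[w_0,C]$ and all $J$ with $3b/w\le|J|\le1/\log N$.

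\subsection{Response to a single pulse}

For $k=k_\alpha$ define
\[
D(q)\theta=\frac{(q\cdot\theta)\,k}{(k\cdot q)^2}-\frac{\theta}{k\cdot q},\qquad
L(q)\theta=D(q)\theta-(D(q)\theta)^0\,v .
\]
The vector $L(q)\theta$ is purely spatial. It is the displacement that a pulse
gives to a free charge. The next lemma shows that the reaction of the plasma
changes it only slightly.

\stm{Lemma 3.2}{Let $1/N\le s\ll1$. Suppose that on the half-space
$k\cdot x\le(n+4)s$ two incident fields differ only by the pulse with coefficient
$\theta=\theta_{\alpha,s,n}$. Let $y$ be the solution with this pulse and $y^0$
the solution without it. While one of $y_z,y_z^0$ is in the half-space,
\begin{equation}
|\bq_z-\bq_z^0|\le C\sigma_ss,\qquad|\by_z-\by_z^0|\le C\sigma_ss^2 .
\label{resp0}
\end{equation}
If $k\cdot y_z(0)\le ns$ and $(n+1)s\le k\cdot y^0_z(t)\le(n+4)s$, then
\begin{equation}
\by_z(t)-\by_z^0(t)=\sigma_ss^2L(q_z^0(t))\theta+O(\sigma_ss^3).
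\label{resp}
\end{equation}}

{\it Proof.} Let $X$ and $W$ be the largest differences while $y_z^0$ is in the
half-space. By Proposition 2.3 the lines agree for $k\cdot x\le ns$. They cross
the remaining slab in a time at most $Cs$, so $X\le CsW$.

Apply Lemma 2.2 on this crossing, with $y^0$ as the unprimed family and
$b=C_*X+\sigma_ss^2$. Then $s\log(2+1/b)\le1$. A source contributes to $B$ only
if its retarded point is in the slab, which requires
$|\bl|-\bm\omega_\alpha\cdot\bl\le4s$. In the bounded range of $\bl$, the
integral of $d^3\bl/|\bl|$ over this paraboloid is at most $Cs$. Thus
$B\le CsW$.

With Eq.~(\ref{nearV}), and with $A$ the potential of the pulse along $y_z^0$, we
find
\[
q_z-q_z^0=\int(k\cdot q_z^0)\,D(q_z^0)\,dA+O(sW+\sigma_ss^3).
\]
Since $\int|dA|\le C\sigma_ss$, this proves Eq.~(\ref{resp0}). The argument is
the same if the two solutions are exchanged.

Now suppose that the line crosses the whole pulse. In the slab $q_z^0$ varies by
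$O(s)$, so the last integral equals $(k\cdot q_z^0)D(q_z^0)A+O(\sigma_ss^2)$.
Hence $\bv_z-\bv_z^0=(k\cdot v_z^0)L(q_z^0)A+O(\sigma_ss^2)$. Integration with
$du=(k\cdot v_z^0)\,dt$ and $\int A\,du=\sigma_ss^2\theta$ gives
Eq.~(\ref{resp}). Q.E.D.

\medskip
For at least one of the ten directions, a pulse moves both components of the
impact parameter.

\stm{Lemma 3.3}{Let
$\Gamma_\alpha(q,q')(t,\theta)=t(\bv-\bv')+[L(q)-L(q')]\theta$, a linear map
between three-dimensional spaces. There is $c_0>0$ such that, whenever
$|\bq|,|\bq'|\le P+1$, the smallest singular value of $\Gamma_\alpha(q,q')$ is at
least $c_0|\bq-\bq'|$ for some $\alpha$.}

The proof is in Appendix B.

\subsection{Total impulse of the close encounters}

Fix $b\in[b_0,\delta]$. Let $\tau\le T$ be the largest time up to which
$|\bx_j-\by_j|\le b$ and $|\bp_j-\bq_j|\le\delta$ for all $j$. For a given
particle $i$ write $d_j=|\bx_i-\bx_j|$ for the true distance and
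$g_j=|\bq_i-\bq_j|$ for the difference of the reference momenta.

\stm{Proposition 3.4}{With a constant independent of $b$, w.o.p.\ every $i$
satisfies
\begin{equation}
\frac1N\sum_{j\ne i}\int_0^\tau\chi_{ij}\,\frac{{\bf 1}\{d_j\le b\}}{d_j^2}\,dt\le Cb .
\label{enc}
\end{equation}}

{\it Proof.} Divide $[0,T]$ into intervals with lengths between $1/(2\log N)$ and
$1/\log N$. Fix $i$ and one such interval $I$.

\smallskip
{\it Step 1: single passages.} Consider times $t\in I\cap[0,\tau]$ with
$d_j\le b$. The reference lines are then within $3b$ of each other, and
$|\bp_i(t)-\bp_j(t_*)|=g_j+O(\delta)$. The invariant $g$ in Eq.~(\ref{Nbody}) is
comparable to this momentum difference. Hence
\begin{equation}
\chi_{ij}\ne0\ \Rightarrow\ d_j\ge\frac{c\,r}{g_j+w_0};\qquad\quad
\chi_{ij}\ne1,\ g_j\ge w_0\ \Rightarrow\ d_j\le\frac{C_2\,r}{g_j}.
\label{cut}
\end{equation}

Suppose that $g_j=w\ge w_0$ at one such time. By Lemma 3.1 and $\delta\ll w_0$,
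throughout $I\cap[0,\tau]$ we have $g_j\asymp w$, and one fixed component of
$\bx_i-\bx_j$ increases at a rate at least $cw$. The times with $d_j\le b$
therefore lie in an interval of length $Cb/w$, and
\begin{equation}
\int_{I\cap[0,\tau]}{\bf 1}\{d_j\ge a\}\,d_j^{-2}\,dt\le\frac{C}{wa}\qquad(a>0).
\label{kick}
\end{equation}

By Eq.~(\ref{count}), at most $C\log^2N$ partners occur with $g_j\le w_0$. By
Eq.~(\ref{cut}), such times contribute at most $CN^{-1/3}|I|$ per partner to the
left side of (\ref{enc}). At most $CN^{2\epsilon}$ partners occur with
$w_0\le g_j\le w_1$, and each contributes at most
$C/(Nr)\le CN^{-1/3-6\epsilon}$. Summed over $I$, these two parts are at most
$Cb_0$.

\smallskip
{\it Step 2: the sequence of scales.} Fix a direction $\alpha$ and a power of two
$w\in[w_1/2,C]$. Let ${\cal C}$ be the set of pairs $(q,q')$ with
$|\bq|,|\bq'|\le P+1$ and $w\le|\bq-\bq'|\le2w$ for which the smallest singular
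value of $\Gamma_\alpha$ is at least $c_0w$. By Lemma 3.3, these $O(\log N)$
classes cover all remaining times.

Let $\kappa\ge8$ be a constant to be chosen. Put $a_m=b\kappa^{-m}$ for
$0\le m\le m_*$, where $m_*$ is the last index with $a_m\ge C_2r/w$. For integer
or half-integer $m$, let ${\cal C}_m$ be the closed neighborhood of ${\cal C}$ of
radius $(m_*-m)w/\log^2N$. Since $m_*\le C\log N$, on all these sets
$w/2\le|\bq-\bq'|\le3w$ and the smallest singular value is at least $c_0w/2$.

Say that $j$ has an {\it $m$-hit} at a time $t\le\tau$ if $d_j\le a_m$ and
$(q_i,q_j)\in{\cal C}_m$ at that time. Let $\nu_m$ be the number of $j$ with an
$m$-hit in $I$. By Eqs.~(\ref{cut}) and (\ref{kick}), the class ${\cal C}$
contributes on $I$ at most
\begin{equation}
\frac{C\kappa}{Nw}\sum_{m=0}^{m_*}\frac{\nu_m}{a_m}.
\label{sum}
\end{equation}

Fix $m<m_*$. Let $C_3w$ bound $|L(q)-L(q')|$ on ${\cal C}_0$, and let $s$ be the
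largest scale with $C_3w\sigma_ss^2\le a_m/4$. Then
\begin{equation}
w\sigma_ss^2\asymp a_m,\qquad s\ll w,\qquad \delta s\ll a_m,\qquad \delta\ll ws .
\label{scales}
\end{equation}
The first relation holds by the choice of $s$. It gives $s^2\ge cr$ and
$s^{2+\beta}\le Ca_mw^{-1}N^\epsilon\log^2N$. Since $C_2r/w\le a_m\le\delta$ and
$w\ge w_1/2$, it follows that
\begin{align*}
(s/w)^{2+\beta}&\le CN^{-(1-\beta)/12+5\epsilon/2}\log^2N\le CN^{-\epsilon/2}\log^2N,\\
\delta s/a_m&\le C\delta N^{\epsilon/2}\,r^{-(1+\beta)/(2+\beta)}\log N
=CN^{-3\epsilon/2}\log N .
\end{align*}
These are the second and third relations. The fourth follows from the first and
the third.

\smallskip
{\it Step 3: prediction from a null plane.} Write $\theta_n=\theta_{\alpha,s,n}$.
Let ${\cal F}_n$ be the $\sigma$-algebra generated by all $z_j$ and all
coefficients except $\theta_n,\theta_{n+4},\theta_{n+8},\dots$. A superscript $0$
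marks the solutions $x^0_j$ and $y^0_j$ obtained by setting these excepted
coefficients to zero. They are ${\cal F}_n$-measurable, and they agree with $x_j$
and $y_j$ in the half-space $k\cdot x\le ns$. Lemma 3.2 applies to $y$ and $y^0$.

Let
\[
J_n=\{t\in[0,T]:\ |k\cdot y_i^0(t)-(n+5/2)s|\le s\}.
\]
Consider the labels $j$, including $i$, with $|\by_i^0-\by_j^0|\le s/4$ at some
time in $J_n$. Let $t_j$ be the time at which $k\cdot y_j^0=(n-1)s$. Freeze the
deviation at that time and define the predicted separation $\bm\xi_j$ by
\[
{\bf e}_j=\bx_j^0(t_j)-\by_j^0(t_j),\qquad
\bm\xi_j(t)=\by_i^0(t)-\by_j^0(t)+{\bf e}_i-{\bf e}_j .
\]
Call $j\ne i$ a {\it candidate} if at some time in $J_n$
\[
|\by_i^0-\by_j^0|\le s/4,\qquad|\bm\xi_j|\le a_m/2,\qquad
(q_i^0,q_j^0)\in{\cal C}_{m+1/2}.
\]
Let $\Delta L_j$ be the value of $L(q_i^0)-L(q_j^0)$ at the first such time, and
put
\[
\Theta_j=\Big\{\theta:\ \min_{t\in J_n}
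|\bm\xi_j(t)+\sigma_ss^2\Delta L_j\theta|\le2a_{m+1}\Big\}.
\]
All these objects are ${\cal F}_n$-measurable.

The derivative of $\bm\xi_j$ is the relative velocity of the lines $y^0_i$ and
$y^0_j$, which varies on $J_n$ by at most $Cs\ll w$. If
$\theta,\theta'\in\Theta_j$, with minimizing times $t,t'$, the bound on the
singular values gives
\[
4a_{m+1}\ge cw\big(|t-t'|+\sigma_ss^2|\theta-\theta'|\big)-Cs|t-t'|
\ge c\,a_m|\theta-\theta'| .
\]
So $\Theta_j$ has diameter at most $C/\kappa$. Let $U_n$ be the number of
candidates, and $Z_n$ the number of candidates with $\theta_n\in\Theta_j$. As
$\theta_n$ is uniform in a disc and independent of ${\cal F}_n$,
\begin{equation}
\Ex[Z_n\,|\,{\cal F}_n]\le C\kappa^{-2}U_n,
\label{cond}
\end{equation}
with $C$ independent of $\kappa$. This inequality does not involve $\tau$.

\smallskip
{\it Step 4: accuracy of the prediction.} Let $\hat t_n$ be the time at which
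$y_i$ crosses $k\cdot x=ns$, if it does so by time $T$. It is
${\cal F}_n$-measurable. For a suitable $C_4$, the interval
$\hat J_n=[\hat t_n-C_4s,\hat t_n+C_4s]$ contains $J_n$ and all the $t_j$.

Suppose that $\hat J_n\subset[0,\tau]$. Since $b\ll s$, the event $x_j(t_j)$ lies
in $k\cdot x\le ns$. By causality ${\bf e}_j$ is then the true deviation at time
$t_j$. The true deviation changes on $\hat J_n$ by at most $C\delta s$. At times
in $J_n$ with $|\by_i^0-\by_j^0|\le s/4$, Eq.~(\ref{resp}) therefore gives
\begin{equation}
\bx_i-\bx_j=\bm\xi_j+\sigma_ss^2[L(q_i^0)-L(q_j^0)]\theta_n+O(\delta s+\sigma_ss^3).
\label{pred}
\end{equation}

By Eq.~(\ref{scales}) the error is $\ll a_m$. For a candidate, replacing the
bracket by $\Delta L_j$ causes an error of the same order. The middle term is at
most $a_m/4$ when $(q_i^0,q_j^0)\in{\cal C}_0$. By Eq.~(\ref{resp0}), passing
between $y$ and $y^0$ changes positions by $\ll s$ and momenta by
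$\ll w/\log^2N$. Consequently, when $\hat J_n\subset[0,\tau]$:
\begin{itemize}
\item[(a)] every candidate has an $m$-hit in $J_n$;
\item[(b)] if $j$ has an $(m+1)$-hit at a time with
$(n+2)s\le k\cdot y_i<(n+3)s$, then $j$ is a candidate and $\theta_n\in\Theta_j$.
\end{itemize}

\smallskip
{\it Step 5: summation.} Put $M=C(Nb^2w^4s+\log^2N)$. By Eq.~(\ref{count}),
w.o.p.\ at most $M$ partners have a $0$-hit in any time interval of length
$2C_4s$.

Let $n$ run through consecutive members of one residue class modulo $4$. The
algebras ${\cal F}_n$ increase, and $Z_n$ is ${\cal F}_{n+4}$-measurable. Since
$e^x\le1+2x$ on $[0,1]$, Eq.~(\ref{cond}) and successive conditioning give
\[
\Ex\exp\Big\{M^{-1}\sum_n\big[\min(Z_n,M)-2C\kappa^{-2}U_n\big]\Big\}\le1 .
\]
Only $|n|\le C/s$ occurs. By Markov's inequality and a union bound, w.o.p.\ every
range of consecutive integers satisfies
\[
\sum_n\min(Z_n,M)\le2C\kappa^{-2}\sum_nU_n+4M\log^2N .
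\]

As this holds for all ranges at once, we may use the random range in which
$\hat J_n\subset I\cap[0,\tau]$. There $Z_n\le U_n\le M$ by (a). The hits of one
partner in $I$ lie in an interval of length $Cb/w\ll s$, while the $\hat t_n$ are
at least $s/2$ apart. So (a) also gives $\sum_nU_n\le C\nu_m$.

By (b), $\sum_nZ_n$ counts every partner with an $(m+1)$-hit in $I$, except for
hits within $2C_4s$ of an end of $I\cap[0,\tau]$. The latter involve at most $2M$
partners. Thus
\begin{equation}
\nu_{m+1}\le C_5\kappa^{-2}\nu_m+CM\log^2N,
\label{rec}
\end{equation}
where $C_5$ is independent of $\kappa$.

Choose $\kappa\ge2C_5$. Then
$\nu_{m+1}/a_{m+1}\le\nu_m/(2a_m)+CM\log^2N/a_m$. By Eqs.~(\ref{scales}) and
(\ref{count}),
\[
\frac{M}{Nwa_m}\le C\Big(\frac{b^2s}{a_m}+\frac{\log^2N}{Nr}\Big)\ll b,\qquad
\frac{\nu_0}{Nwa_0}\le C\Big(bw^3|I|+\frac{\log^2N}{Nr}\Big).
\]
Hence (\ref{sum}) is at most $Cbw^3|I|$ plus a term $\ll b$. Summing over $I$,
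$w$ and $\alpha$ gives Eq.~(\ref{enc}). Only polynomially many exceptional events
have been excluded. Q.E.D.

\subsection{Probability of meeting the cutoff}

\stm{Proposition 3.5}{Let $b=N^{-1/3+\epsilon/8}$ and suppose that $\tau=T$
w.o.p. For fixed $i$ and $T'<T$, the probability that $\chi_{ij}(t)\ne1$ for some
$j\ne i$ and some $t\in[0,T']$ is at most $N^{-c}$.}

{\it Proof.} If $\chi_{ij}\ne1$ then $d_j\le CN^{-1/3}\le b$. By Lemma 3.1, the
probability that this happens before $\tau$ with $g_j\le w_1$ is at most
$CNb^2w_1^4\ll1$. If it happens with $g_j>w_1$, then by Eq.~(\ref{cut}) there is
an $m_*$-hit in one of the $O(\log N)$ classes.

Fix a class. Let $\bar\nu_m$ be the expected number of pairs $(j,I)$ such that
$j$ has an $m$-hit in $I$ before the time $T-m/\log^2N$. This time exceeds $T'$.
By Lemma 3.1, $\bar\nu_0\le CNb^2w^4$.

Sum Eq.~(\ref{cond}) over the $n$ with
$C_4s\le\hat t_n\le T-(m+1)/\log^2N$. This condition is ${\cal F}_n$-measurable,
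so we may take expectations. When $\tau=T$, statements (a) and (b) apply to these
$n$ and cover all relevant $(m+1)$-hits after time $2C_4s$. The event $\tau<T$ is
negligible because all counts are polynomially bounded.

Before time $2C_4s$ the deviations are at most $C\delta s\ll a_m$. An
$(m+1)$-hit there brings the reference lines within $a_m$, and Lemma 3.1 bounds
the expected number of such partners by $CNa_m^2w^4$. Altogether,
\[
\bar\nu_{m+1}\le C_6\kappa^{-2}\bar\nu_m+CNa_m^2w^4,
\]
with $C_6\ge2$ independent of $\kappa$. Since $\kappa^{m_*}\le N$ and
$a_{m_*}\le\kappa C_2r/w$, iteration gives
\[
\bar\nu_{m_*}\le C_\kappa C_6^{m_*}Na_{m_*}^2w^4
\le C_\kappa'\,N^{1-2\gamma+\log C_6/\log\kappa}.
\]
Because $\gamma>1/2$, this is $\ll1$ for large $\kappa$. Q.E.D.

\section{Decoupling of world lines and factorization}

\subsection{The Hakim--Israel--Kandrup solution at finite $N$}

\stm{Theorem 4.1}{Let Assumption 2.1 and the conditions (\ref{range}) hold. For
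$\beta=0$ this allows every $\gamma\in(1/2,2/3)$. For large $N$ the following
statements hold, with probabilities taken over the $z_i$ and the wave.

(i) With probability at least $1-\exp(-\frac12\log^2N)$, Eq.~(\ref{Nbody}) has a
unique solution on $[0,T]$, and
\begin{equation}
\max_i\sup_{t\le T}\big(|\bx_i-\by_{z_i}|+|\bp_i-\bq_{z_i}|\big)
\le\Delta_N\equiv N^{-1/3}e^{C\sqrt{\log N}} .
\label{main}
\end{equation}

(ii) Fix a particle $i$ and $T'<T$. With probability at least $1-N^{-c}$, this
particle is acted on throughout $[0,T']$ by the unmodified Li\'enard--Wiechert
fields of all the others.}

{\it Proof.} Fix $b\in[b_0,\delta/4]$. We first collect estimates whose constants
do not depend on $b$.

\smallskip
{\it Step 1: independent lines.} Condition on the wave and on $z_i$. The bound on
sums of indicators shows that w.o.p.
\begin{equation}
\#\{j\ne i:\ |\by_i(t)-\by_j(t)|\le\varrho\}\le CN\varrho^3
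\quad\text{for all }i,\ t\in[0,T],\ \varrho\ge b_0 .
\label{dens}
\end{equation}
The variables ${\cal I}_b(y_i,y_j)$ are independent, bounded by $C/b^2$, and of
variance at most $C/b$. Bernstein's inequality gives w.o.p.
\begin{equation}
\Big|\frac1N\sum_{j\ne i}{\cal I}_b(y_i,y_j)-\int{\cal I}_b(y_i,y_z)f_0\,dz\Big|
\le C\Big(\frac{\log N}{\sqrt{Nb}}+\frac{\log^2N}{Nb^2}\Big)\le Cb
\label{LLN}
\end{equation}
for all $i$ and all time intervals. For both bounds it suffices to use dyadic
$\varrho$ and a time grid of spacing $N^{-2}$.

We work on the event where these bounds hold and Proposition 3.4 holds with $4b$
in place of $b$. In Steps 2 and 3 we consider times up to which all position
deviations are at most $b$ and all momentum deviations at most $\delta$. At such
times Eq.~(\ref{dens}) also holds for the true positions, for $\varrho\ge b$.

\smallskip
{\it Step 2: averaged accelerations.} Let
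\[
{\cal A}(t)=\max_i\sup_{t'\le t}\frac1b\int_{t'-b}^{t'}|dp_i| .
\]
This is finite by Lemma 2.4 and vanishes for $t\le0$. We estimate the impulse in
a window $[t'-b,t']$ by Eq.~(\ref{size}). The incident field and the terms
$d_j^{-2}$ contribute at most $Cb$, by Eqs.~(\ref{enc}) and (\ref{dens}).

The retarded times of source $j$ fill an interval of length at most $Cb$, which
ends before $t'-c\,d_j(t')$. The variation of $p_j$ on it is at most
$Cb\,{\cal A}(t'-c\,d_j(t'))$. For the at most $CNb^3$ sources with
$d_j(t')\le6b$ we use $\chi_{ij}/d_j\le C/r$. For the others,
$d_j\asymp d_j(t')$ in the window. Splitting these at a fixed distance $\eta$ and
using Eq.~(\ref{dens}), we find
\[
{\cal A}(t)\le C+C(b^3/r+\eta^2)\,{\cal A}(t)+C{\cal A}(t-c\eta).
\]
Here $b^3/r\le b$. For small $\eta$ the middle term can be absorbed, and a
bounded number of iterations gives ${\cal A}\le C$.

\smallskip
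{\it Step 3: the near field.} The part of the true force not included in the far
impulses comes from $d_j\le4b$. Its terms $d_j^{-2}$ have total impulse at most
$Cb$ by Proposition 3.4. By Step 2, its acceleration terms contribute at most
$C(b^3/r)b$ per window, hence at most $Cb^3/r\le Cb$ in total. The near field of
the reference solution also contributes at most $Cb$, by Eq.~(\ref{nearV}).

\smallskip
{\it Step 4: iteration.} Let $X$ and $W$ be the running maxima of the deviations,
and let $E=\Lambda X+W$ with $\Lambda=\sqrt{\log N}$. Apply Lemma 2.2 with the
reference lines as primed lines and with mass $1/N$ on each label $j\ne i$.
Equation (\ref{dens}) supplies the hypothesis on $\mu$, and Step 2 gives
$V\le Ch$ for $h=c/\Lambda$. The remaining impulses are bounded by
Eq.~(\ref{LLN}) and Step 3. Thus Eq.~(\ref{step}) holds with $e=Cb$, provided
$C_*X\le b$ and $W\le\delta$. We may take $C_1\ge1$.

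Put $E_n=\Lambda b_0(4C_1)^n$. On the step from $nh$ to $(n+1)h$ use the
deterministic value $b=C_*E_{n+1}/\Lambda$. There are at most $C\Lambda$ steps,
so all $E_n$ are at most $\Delta_N\ll\delta$, and all these values of $b$ are
allowed.

Suppose that $E(nh)\le E_n$. As long as $E(t)\le E_{n+1}$ during the step,
Eq.~(\ref{step}) gives
\[
E(t)\le C_1(E_n+CE_{n+1}/\Lambda)\le E_{n+1}/2 .
\]
By continuity $E\le E_{n+1}$ on the whole step. Since $E(0)=0$, induction proves
Eq.~(\ref{main}) w.o.p.

In particular the momenta stay below $P+2$, so the truncation never acts. Any
solution of Eq.~(\ref{Nbody}) agrees with the truncated one until a momentum
reaches $P+2$, and therefore agrees with it on $[0,T]$. This proves (i). It also
verifies the hypothesis of Proposition 3.5, which gives (ii). Q.E.D.

\subsection{Many-body distribution functions}

Let $\Phi$ be a functional of $n\le N$ world lines. Assume that $|\Phi|\le1$ and
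that $\Phi$ has Lipschitz constant $1$ for the distance on the left of
Eq.~(\ref{main}). It may involve a different time for each particle. In
expectations we use the truncated solution on the exceptional event of Theorem
4.1.

\stm{Corollary 4.2}{(i) Fix $\sigma\in(0,\sigma_0]$, so that the wave does not
depend on $N$. For almost every wave and all sufficiently large $N$,
Eq.~(\ref{main}) holds with probability at least $1-\exp(-\frac14\log^2N)$ over
the $z_i$ alone. For all such $n$ and $\Phi$,
\begin{equation}
\Big|\Ex_z\Phi(x_1,\dots,x_n)-\int\Phi(y_{z_1},\dots,y_{z_n})
\prod_{i=1}^nf_0(z_i)\,dz_i\Big|\le2\Delta_N .
\label{fact}
\end{equation}

(ii) Let $\sigma=N^{-\epsilon}$, and take probabilities and expectations over the
wave as well. Then Eqs.~(\ref{main}) and (\ref{fact}) hold for the reference
lines of the unperturbed solution of Assumption 2.1, with $\Delta_N$ replaced by
$N^{-\epsilon+o(1)}$.}

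{\it Proof.} Consider the waves for which the conditional probability of failure
exceeds $\exp(-\frac14\log^2N)$. By Markov's inequality they have measure at most
$\exp(-\frac14\log^2N)$. This is summable in $N$, so the Borel--Cantelli lemma
gives the first assertion. Equation (\ref{fact}) follows because the $y_{z_i}$
are independent once the wave is fixed. Part (ii) follows from Theorem 4.1 and
Proposition 2.3 with $\eta=CN^{-\epsilon}$. Q.E.D.

\medskip
{\it Remark.} Equation (\ref{main}) is the HIK decoupling, with $z\mapsto y_z$ as
the map from phase points to world lines that Ref.~\cite{Tian} postulates.
Equation (\ref{fact}) is the factorization theorem, with an error uniform in
$n\le N$. Its one-body factor obeys the closed equation (\ref{VM}), which
contains no cutoff.

\section{Some remarks on further problems}

We have justified the decoupling of world lines and the closed covariant kinetic
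equation for retarded electromagnetic forces, in a regime where a typical
particle obeys the equation for point charges. The result has three limitations.

First, it requires a typical incident wave, which may be arbitrarily weak. We do
not prove it for one prescribed smooth field with no perturbation. Smoother waves
give a smaller range of $\gamma$, but by Eq.~(\ref{range}) every H\"older
exponent $\beta<1$ still allows $\gamma>1/2$. The ensemble of waves and the
initial surface single out a frame, although the equations of motion do not.

Second, a cutoff remains, and it is wider for slow pairs. For $\gamma>2/3$ one
encounter can transfer a momentum $N^{\gamma-1}$ larger than $N^{-1/3}$. We
therefore expect, but have not proved, that Eq.~(\ref{main}) fails in that range.
Slow pairs would cause the same difficulty under a velocity-independent cutoff of
radius $N^{-\gamma}$. Going further seems to require a separate treatment of the
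strongly deflected particles.

Third, in mean-field scaling collisions are a correction to Eq.~(\ref{VM}).
Theorem 4.1 bounds their total effect by $\Delta_N$, but it does not identify the
collision term of Ref.~\cite{Tian}. That would require the asymptotic
distribution of the impact parameters, for which Sec.~III gives only upper
bounds.

\appendix

\section{The truncated $N$-body system}

We prove Lemma 2.4. Constants here may depend on $N$. With momenta at most $P+3$,
$\chi_{ij}$ vanishes unless $t-t_*=|\bl|\ge cr$. On a time step of length $cr/2$,
each particle is therefore driven only by parts of the other lines from earlier
steps. We may continue those lines straight through the step without changing the
force.

By Eq.~(\ref{HG}), the equation of one particle then has the form
\[
d\bp=\tilde K(x,p)\,dt+\sum_a\tilde H_a(x,p)\,d[\tilde G_a(x(t))] .
\]
The finite sum runs over the sources and the ten waves. All coefficients are
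Lipschitz once $G$ is cut off near $\ell=0$, where $\chi_{ij}$ vanishes.

For two solutions, the integration by parts used in Lemma 2.2 gives
$W(t)\le C\int^tW$. This proves uniqueness. For existence, mollify the
$\tilde G_a$. The resulting solutions have uniformly Lipschitz momenta, so a
subsequence converges uniformly. The Stieltjes integrals converge because the
integrators converge uniformly and have bounded variation. Finitely many steps
cover $[0,T]$. The same compactness argument, together with uniqueness, gives
continuous dependence on the data.

Finally let two incident fields agree on a past set, and suppose that the
solutions agree there during the earlier steps. The force at an event of the set
involves only the field and the sources in the set. While a line of the first
solution stays in the set, it therefore also solves the second equation.
Uniqueness and induction over the steps prove the last claim. Q.E.D.

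\section{Choice of the direction of the wave}

We prove Lemma 3.3. Fix $k=(1,\bm\omega)$, put $\bar k=(1,-\bm\omega)/2$, and let
$e_1,e_2$ be orthonormal spatial vectors perpendicular to $\bm\omega$. With
$\lambda=1/(k\cdot q)\asymp1$, write
\[
\lambda q=\bar k+\pi_1e_1+\pi_2e_2+\zeta k,\qquad
\zeta=\tfrac12(\lambda^2+|\bm\pi|^2).
\]
Then $D(q)e_a=-\lambda(e_a+\pi_ak)$. Let $\Delta$ denote the difference of the
values at $q$ and $q'$, and let $\bar\lambda=(\lambda+\lambda')/2$.

The vectors $\Delta L\,e_a$ and $\Delta D\,e_a$ agree modulo $q$ and $q'$. Hence
\begin{align*}
|\det\Gamma|&\asymp|\det(\lambda q,\lambda'q',\Delta D\,e_1,\Delta D\,e_2)|\\
&\asymp\big|\Delta\lambda\,[\Delta\lambda\,\Delta\zeta
-\Delta(\lambda\bm\pi)\cdot\Delta\bm\pi]\big|
=\bar\lambda\,\big|\Delta\lambda\,[(\Delta\lambda)^2-|\Delta\bm\pi|^2]\big| .
\end{align*}
Define $\vartheta\ge1$ by $\vartheta+1/\vartheta=1+q\cdot q'$. The identity
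$2\lambda\lambda'\,q\cdot q'=\lambda^2+\lambda'^2+|\Delta\bm\pi|^2$ gives
\[
(\Delta\lambda)^2-|\Delta\bm\pi|^2
=2(\lambda'-\vartheta\lambda)(\lambda'-\lambda/\vartheta).
\]
Since $\lambda'-a\lambda=\lambda\lambda'\,k\cdot(q-aq')$ for every real $a$, we
obtain
\[
|\det\Gamma|\asymp\prod_{a=1,\ \vartheta,\ 1/\vartheta}|k\cdot(q-aq')| .
\]

The three vectors $n=q-aq'$ do not depend on $k$. Each has norm at least
$c|\bq-\bq'|$, because ${\bf n}-n^0\bv'=q^0(\bv-\bv')$. Any four of the
$k_\alpha$ form a basis. So for a small fixed $c$ and any vector $n$, at most
three indices $\alpha$ satisfy $|k_\alpha\cdot n|<c|n|$.

The three vectors thus exclude at most nine of the ten directions. For a
remaining direction, $|\det\Gamma_\alpha|\ge c|\bq-\bq'|^3$. All singular values
of $\Gamma_\alpha$ are at most $C|\bq-\bq'|$, so the smallest is at least
$c_0|\bq-\bq'|$. Q.E.D.

\end{document}
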